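\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tS}{\widetilde S}

\title[A converse to the Bernstein--Robinson theorem]{Compact perturbations without invariant subspaces: a converse to the Bernstein--Robinson theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a method for constructing Hilbert space operators without non-trivial invariant closed subspaces whose image in the Calkin algebra is prescribed. We prove that a quasinilpotent operator has a compact perturbation without non-trivial invariant closed subspaces if and only if none of its powers is compact, and that the perturbation can be taken arbitrarily small. We also settle the corresponding question for operators whose essential spectrum contains a disc touching its outer boundary, and we determine the norm closure of the set of operators without non-trivial invariant closed subspaces.
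\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a complex separable Hilbert space of infinite dimension. An operator on $H$ is called \emph{transitive} if $\{0\}$ and $H$ are its only invariant closed subspaces. On suitable Banach spaces, such operators were found by Enflo \cite{En} and Read \cite{R1,R2}, and Read \cite{R3} obtained a quasinilpotent one on $\ell_1$. Grivaux and Roginskaya \cite{GR} unified Read's constructions and examined why they stop short of the Hilbert space. One obstacle that they point out is Lomonosov's inequality \cite{Lo}: for every $T\in\mathcal B(H)$ there are non-zero vectors $x,y$ such that
\begin{equation}\label{lom}
|\ip{p(T)x}{y}|\le \|p(T)\|_e\qquad\text{for every polynomial }p,
\end{equation}
where $\|\cdot\|_e$ is the essential norm. The image $\pi(T)$ of $T$ in the Calkin algebra therefore constrains any construction.

A transitive operator on $H$ was recently obtained in \cite{Cl}; see \cite{Ta} for an exposition. Badea \cite{Ba} found quasinilpotent examples near the infinite ampliation of any nilpotent matrix, and an operator without non-trivial invariant closed subsets is constructed in \cite{BCNR}. These operators are limits of towers of matrices in which each level is almost copied into the next one, and their essential part comes out of the construction. The examples of \cite[Theorem A]{Ba}, for instance, are quasidiagonal and satisfy $\|p(T)\|_e=\|p(T)\|$ for all $p$.

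Now that invariant subspaces are known not to exist in general, one would like to know which hypotheses force them to exist. We consider this question for hypotheses which depend only on $\pi(T)$. Three of them are classical. Every compact perturbation of $T$ has a non-trivial invariant closed subspace as soon as
\begin{itemize}
\item[(O1)] the essential spectrum $\sigma_e(T)$ is disconnected, or
\item[(O2)] $T-\lambda$ is semi-Fredholm of non-zero index for some $\lambda$, or
\item[(O3)] $p(T)$ is compact for some non-zero polynomial $p$.
\end{itemize}
Indeed, if $S$ is transitive then neither $S$ nor $S^*$ has an eigenvalue. So $S-\lambda$ is invertible whenever it is semi-Fredholm, and $\sigma_e(S)=\sigma(S)$ is connected by the Riesz decomposition theorem. This accounts for (O1) and (O2). The case (O3) is the theorem of Bernstein and Robinson \cite{BR}, which extends that of Aronszajn and Smith \cite{AS}.

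Our first result shows that for \emph{Riesz operators}, that is when $\sigma_e(T)=\{0\}$, there is no other obstruction.

\begin{theorem}\label{th1}
Let $T$ be a Riesz operator on $H$. The following assertions are equivalent:
\begin{enumerate}
\item no power of $T$ is compact;
\item there is a compact operator $K$ such that $T+K$ is transitive.
\end{enumerate}
If they hold and $T$ is quasinilpotent, then $\|K\|$ can be made arbitrarily small.
\end{theorem}

Thus a quasinilpotent element of the Calkin algebra lifts to a transitive operator exactly when it is not nilpotent. In particular no rate of decay of $\|T^n\|_e$ can replace the compactness of a power of $T$.

\begin{corollary}\label{cor1}
For every sequence $(\omega_n)_{n\ge1}$ of positive numbers there is a transitive quasinilpotent operator $T$ with $\|T\|=1$ and $\|T^n\|_e\le\omega_n$ for all $n\ge1$.
\end{corollary}

The second result concerns large essential spectra. The \emph{outer boundary} of a compact subset of $\C$ is the boundary of the unbounded component of its complement.

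\begin{theorem}\label{th2}
Suppose that $\sigma_e(T)$ contains a closed disc of positive radius which meets the outer boundary of $\sigma_e(T)$. Then $T$ has a transitive compact perturbation if and only if neither (O1) nor (O2) holds. If moreover $\sigma(T)$ is connected, the perturbation can be made arbitrarily small.
\end{theorem}

Such a disc exists whenever $\sigma_e(T)$ has non-empty interior and connected complement. It follows that, modulo the compact operators, transitive operators can contain anything as a direct summand.

\begin{corollary}\label{cor2}
Let $A\in\mathcal B(H)$ be arbitrary, and let $N$ be a normal operator on $H$ whose spectrum is a closed disc of positive radius containing $\sigma(A)$. Then $A\oplus N$ has arbitrarily small transitive compact perturbations.
\end{corollary}

We also obtain a complete description of the limits of transitive operators.

\begin{corollary}\label{cor3}
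An operator $T$ is a norm limit of transitive operators if and only if $\sigma(T)$ and $\sigma_e(T)$ are connected and (O2) does not hold.
\end{corollary}

Both theorems come from a single statement. Let $\RR(T)$ be the closure in the Calkin algebra of the set of all $r(\pi(T))$, where $r$ is a rational function with poles off $\sigma_e(T)$. We call $\lambda$ a \emph{Laurent point} of $T$ if there are non-zero continuous linear functionals $\varphi_n$, $n\in\Z$, on $\RR(T)$ such that
\begin{equation}\label{laurent}
\varphi_{n+1}(r)=\varphi_n\big((\pi(T)-\lambda)r\big)\quad(n\in\Z,\ r\in\RR(T)),\qquad \lim_{n\to+\infty}\|\varphi_n\|^{1/n}=0.
\end{equation}

\begin{theorem}\label{th3}
Suppose that $T$ satisfies neither (O1) nor (O2), and has a Laurent point on the outer boundary of $\sigma_e(T)$. Then $T+K$ is transitive for some compact operator $K$. If $\sigma(T)$ is connected, $\|K\|$ can be made arbitrarily small.
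\end{theorem}

The proof does not use the existence of transitive operators. It relies on three classical approximation theorems, which are stated in Section \ref{sec:approx}. We do not prove that (O1)--(O3) are the only obstructions for all operators: self-adjoint and unitary operators, for instance, have no Laurent point.

Section \ref{sec2} describes the method and defines the operators with which we work. Section \ref{sec3} provides a perturbation which imposes a constraint on all invariant subspaces. The inductive step is carried out in Section \ref{sec4}, and Theorem \ref{th3} is proved in Section \ref{sec5}. The other results are deduced from it in Section \ref{sec6}, and Section \ref{sec7} collects some remarks.

\section{Operators with a Laurent quotient}\label{sec2}

Inner products are linear in the first variable, $(u\otimes v)x=\ip xv u$, and $P_X$ is the orthogonal projection onto $X$. An \emph{annihilating pair} for an operator $S$ is a pair of unit vectors $(x,y)$ with $\ip{S^nx}{y}=0$ for all $n\ge0$. The operator $S$ is transitive exactly when it has no such pair.

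\subsection{An informal introduction}
Up to a small compact perturbation, $T$ contains infinitely many copies of a representation $Q$ of $\pi(T)$ as direct summands. We use them up one after another. At each stage the current operator $S$ has as a quotient the multiplication by $z$ on a space of formal Laurent series. This quotient is a compact weighted shift, of the kind studied by Donoghue \cite{Do}, and a series with a pole generates all series with a pole of lower order. The Laurent point provides an injective intertwiner from this shift to a quotient of $Q$, in the spirit of the compact quasi-affine transforms of Foia\c s and Pearcy \cite{FP}. Let $G$ be the resulting map on the whole space.

One step adds finitely many polar coefficients to the series. Most of them come from many copies of $Q$, called \emph{slots}, in each of which we read the difference between the component of a vector $x$ and a small multiple of $Gx$. A unit vector $x$ for which $Gx$ is not too small cannot make all these readings vanish. It therefore acquires a new pole, and generates the whole of the previous quotient.

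The difficulty is to keep this information during the later steps. For this we attach long Jordan chains of very small norm, called \emph{amplifiers}, between the new coordinates. They force every annihilating pair $(x,y)$ to have a cut: the readings of $x$ almost vanish before it, and the coordinates of $y$ almost vanish after it. The new components of $y$ then act on the orbit of $x$ like a vector $G^*w$. The norm of $w$ is controlled by the product of the norms of the new components of $x$ and $y$, and these products are summable.

Two features are taken from \cite{Cl}, as presented in \cite{Ba,Ta}: the use of slots, and the use of orders of vanishing along a Jordan chain, made uniform by compactness. The amplifiers are related to the fans of Read's operators \cite{R2,GR}, which also make a small perturbation dominate high powers. The cut replaces the averaging argument of \cite{Cl}, which needs polynomials acting independently on different slots.

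\subsection{Some approximation results}\label{sec:approx}
Until the end of Section \ref{sec5}, $T$ is as in Theorem \ref{th3}, and we translate it so that the Laurent point is $0$. We write $\sigma=\sigma_e(T)$, and $\Omega$ for the unbounded component of $\C\setminus\sigma$. Thus $\sigma$ is connected and $0\in\partial\Omega$. Since (O2) fails, $T-\lambda$ is not semi-Fredholm for any $\lambda\in\sigma$.

Let $\CC$ be the class of operators $R$ on separable Hilbert spaces such that $\sigma(R)=\sigma$ and $R-\lambda$ is not semi-Fredholm for any $\lambda\in\sigma$. We use the following theorems.

\smallskip
\noindent\textbf{(A)} (Apostol \cite{Ap}; see \cite[Theorem 3.48]{He}.) \emph{Suppose that $R-\lambda$ is not semi-Fredholm for $\lambda\in\sigma$, and is Fredholm of index $0$ for $\lambda\notin\sigma$. If $\varepsilon>0$ and all isolated points of $\sigma(R)$ are within distance $\varepsilon$ of $\sigma$, then $R+K\in\CC$ for some compact $K$ with $\|K\|<2\varepsilon$.}

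\smallskip
\noindent\textbf{(B)} (Apostol, Foia\c s and Voiculescu \cite{AFV}.) \emph{An operator is a norm limit of nilpotent operators if and only if its spectrum and its essential spectrum are connected and contain $0$, and it does not satisfy (O2).}

\smallskip
\noindent\textbf{(C)} (Voiculescu \cite{Vo}.) \emph{Let $\rho$ be a unital representation, on a separable Hilbert space, of the unital $C^*$-algebra generated by $\pi(R)$. Then $R\oplus\rho(\pi(R))$ is unitarily equivalent to arbitrarily small compact perturbations of $R$.}

\smallskip
By (A) we may assume that $T\in\CC$. This costs a compact perturbation, which is arbitrarily small if $\sigma(T)$ is connected. Spectra will be controlled by the following elementary property of triangular matrices.

\begin{fact}\label{three}
Let $X$ be an invariant closed subspace of $R$. If two of the operators $R$, $R|_X$ and $P_{X^\perp}R|_{X^\perp}$ have their spectrum in $\sigma$, so has the third.
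\end{fact}

\begin{lemma}\label{cut}
Let $R\in\CC$ and let $C$ be a finite set of vectors. Each of the following properties holds for some $R'\in\CC$ with $R'-R$ compact and of arbitrarily small norm:
\begin{itemize}
\item[(a)] $C$ lies in a finite-dimensional invariant subspace of $R'$ on which $R'$ is nilpotent;
\item[(b)] the same with $R'^*$ in place of $R'$;
\item[(c)] there are vectors $a,b$ with $R'a=0$, $R'^*b=0$ and $\ip ab=\|b\|=1$.
\end{itemize}
\end{lemma}

\begin{proof}
We start with a remark. Let $R_1$ be a small finite rank perturbation of $R$ which is nilpotent on a finite-dimensional invariant subspace $M$. The compression of $R_1$ to $M^\perp$ has the same semi-Fredholm points and indices as $R$. Its spectrum lies in $\sigma(R_1)$, hence in a small neighbourhood of $\sigma$, by upper semicontinuity of the spectrum at $R$. By (A), there is a small compact operator $K=P_{M^\perp}KP_{M^\perp}$ with $R_1+K\in\CC$.

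For (a), choose by (B) a nilpotent $V$ close to $R$. Apply the remark to $M=\spn\bigcup_{n\ge0}V^nC$ and $R_1=R+(V-R)P_M$. Assertion (b) is (a) applied to $R^*$, with $\sigma$ replaced by its conjugate.

For (c), we may suppose by (b) that $R^*b=0$ for a unit vector $b$, so that the range of $R$ lies in $b^\perp$. The restriction $R|_{b^\perp}$ belongs to $\CC$. Applying (a) to it, we may also suppose that $Rb$ lies in a finite-dimensional invariant subspace $M_0\subseteq b^\perp$ on which $R$ is nilpotent. Let $\eta>0$ be small. As $R$ is not semi-Fredholm, there is a unit vector $u$ orthogonal to $M_0$ and $b$ with $\|Ru\|<\eta$. Put
\[R_1=R-(Ru+\eta Rb)\otimes u,\qquad a=b+u/\eta .\]
Then $R_1a=0$, $R_1^*b=0$, and $R_1$ is nilpotent on the invariant subspace $M=M_0\oplus\C u\oplus\C b$. The correction $K$ given by the remark preserves these two equalities.
\end{proof}

\subsection{Definition of the operator $Q$}
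Let $q=\pi(T)$, and let $\mathfrak A$ be the unital $C^*$-algebra that it generates. Note that $\RR(T)\subseteq\mathfrak A$.

\begin{proposition}\label{model}
There are a unital representation $\rho$ of $\mathfrak A$ on a separable Hilbert space $Z$, a closed subspace $W\subseteq Z$, and non-zero vectors $e_n\in W$, $n\in\Z$, with the following properties. If $Q=\rho(q)$ and $Q_W=P_WQ|_W$, then $Q^*W\subseteq W$, both $Q$ and $Q_W$ belong to $\CC$, and
\[Q_We_n=e_{n+1}\quad(n\in\Z),\qquad \lim_{n\to+\infty}\|e_n\|^{1/n}=0 .\]
\end{proposition}

\begin{proof}
Extend the functionals $\varphi_n$ to $\mathfrak A$ with the same norm. Like any bounded functional on a separable unital $C^*$-algebra, $\varphi_n$ can be written $\varphi_n(r)=\ip{\rho_n(r)u_n}{v_n}$, where $\rho_n$ is a unital representation on a separable space, $\|v_n\|=1$ and $\|u_n\|=\|\varphi_n\|$. Put
\[\rho'=\bigoplus_{n\in\Z}\rho_n,\qquad v=\sum_{n\in\Z}2^{-|n|}v_n,\qquad W'=\overline{\{\rho'(r)^*v:\ r\in\RR(T)\}},\]
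and $e_n=2^{|n|}P_{W'}u_n$. Then $\ip{e_n}{\rho'(r)^*v}=\varphi_n(r)$ for $r\in\RR(T)$. Hence $e_n\ne0$, and (\ref{laurent}) gives $P_{W'}\rho'(q)e_n=e_{n+1}$ and $\|e_n\|^{1/n}\to0$. The space $W'$ is invariant under the adjoints of $\rho'(q)$ and of $(\rho'(q)-\lambda)^{-1}$, $\lambda\notin\sigma$. So the compression of $\rho'(q)$ to $W'$ has its spectrum in $\sigma$.

Let $\rho''$ be a faithful unital representation of $\mathfrak A$ of infinite multiplicity on a separable space $Z''$. For $\lambda\in\sigma$ the element $q-\lambda$ is neither left nor right invertible, so $\rho''(q)\in\CC$. Take $\rho=\rho'\oplus\rho''$ and $W=W'\oplus Z''$.
\end{proof}

\subsection{Spaces of Laurent series}
Fix a small number $t_0\in(0,1)$. For $n\ge0$ put
\[t_n=\min\Big\{t_0,\ \max\Big(\frac{t_0}{n+1},\ \sup_{k>n}\|e_k\|^{1/(2k)}\Big)\Big\},\qquad \gamma_n=t_0t_1\cdots t_{n-1},\]
with $\gamma_0=1$. The sequence $(t_n)$ is non-increasing and tends to $0$. Hence $\gamma_{n+k}\le\gamma_n\gamma_k$ and $\gamma_n^{1/n}\to0$. Moreover
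\begin{equation}\label{weights}
\|e_n\|\le\gamma_n^2\ \text{ for large }n,\qquad \gamma_{n+k}\ge\gamma_n\Big(\frac{t_0}{n+k+1}\Big)^k\ \text{ for }n,k\ge0 .
\end{equation}
Let $\beta_n=(n+1)\gamma_n$ for $n\ge0$ and $\beta_n=1$ for $n<0$. For $d\ge0$, let $\LL_d$ be the Hilbert space of formal series $u=\sum_{n\ge-d}c_nz^n$ with $\|u\|^2=\sum|c_n|^2\beta_n^2<\infty$. Multiplication by $z$ is a compact quasinilpotent weighted shift on $\LL_d$. The \emph{order} of $u\neq0$ is the least $n$ with $c_n\ne0$.

\begin{lemma}\label{series}
(a) If $u\in\LL_d$ has order $-k\le0$, the closed span of $\{z^nu:n\ge0\}$ is $\LL_k$.

(b) The formula $\Theta z^n=e_n$ defines on each $\LL_d$ a compact injective operator $\Theta$ with values in $W$, and $\Theta z=Q_W\Theta$.
\end{lemma}

\begin{proof}
(a) For $0\le j\le n$ we have $\beta_n/(\beta_j\beta_{n-j})\le 1/(j+1)+1/(n-j+1)$. By the Cauchy--Schwarz inequality, $\LL_0$ is a Banach algebra, up to a constant factor in the norm. It is generated by the quasinilpotent element $z$, so its elements of order $0$ are invertible. Since $z^ku$ is one of them, the closed span contains $\LL_0$. Finally $u,zu,\dots,z^{k-1}u$ span $\LL_k$ modulo $\LL_0$.

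(b) By (\ref{weights}), $\Theta$ is a Hilbert--Schmidt operator, and clearly $\Theta z=Q_W\Theta$. Suppose that $\Theta u=0$ with $u\ne0$. Multiplying by $z^d$, we may assume that $u$ has order $k\ge0$. By (\ref{weights}), $\sum_n\gamma_n^2/\gamma_{n+k}<\infty$. So $z^{-k}u$ belongs to the Banach algebra $\mathcal A$ of power series with $\sum|c_n|\gamma_n^2<\infty$, in which it is invertible for the same reason as above. The map $z^n\mapsto e_{n+k}$ extends to a bounded operator from $\mathcal A$ to $W$. Its kernel is a closed ideal containing $z^{-k}u$, hence containing $1$. This contradicts $e_k\neq0$.
\end{proof}

\subsection{Admissible pairs}
We work on the space
\[\HH=\HH_0\oplus Z\oplus Z\oplus\cdots,\qquad \HH_0=H\oplus\ell_2(Z),\]
and denote by $\HH_m$ the sum of $\HH_0$ and the first $m$ copies of $Z$ which follow it. Let $\widehat T$ act as $T$ on $H$ and as $Q$ on every copy of $Z$, including those in $\HH_0$. By (C), \emph{it suffices to find arbitrarily small transitive compact perturbations of $\widehat T$.}

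A pair $(S,\Pi)$ is \emph{admissible} if, for some $m$ and $d$,
\begin{itemize}
\item $S=S'\oplus Q\oplus Q\oplus\cdots$, where $S'$ acts on $\HH_m$, and $\sigma(S)=\sigma$;
\item $\Pi:\HH\to\LL_d$ is a bounded surjection which vanishes on $\HH_m^\perp$, and $\Pi S=z\Pi$.
\end{itemize}
The copies of $Z$ orthogonal to $\HH_m$ are called \emph{fresh}. To an admissible pair we attach
\[Y=(\ker\Pi)^\perp,\qquad P=P_Y,\qquad G=\Theta\Pi .\]
The subspace $Y\subseteq\HH_m$ is invariant under $S^*$, which is quasinilpotent on it. The operator $G=GP$ is compact and injective on $Y$, and $GS=Q_WG$. We write $Y^+,P^+,G^+$ and $Y_n,P_n,G_n$ for the objects attached to pairs $(S^+,\Pi^+)$ and $(S_n,\Pi_n)$.

\begin{fact}\label{start}
There is an admissible pair $(S_0,\Pi_0)$ such that $S_0-\widehat T$ is compact and has norm at most $3t_0$.
\end{fact}

\begin{proof}
On the $j$-th summand of $\ell_2(Z)$, $j\ge0$, replace $Q$ by a compact perturbation $Q_j\in\CC$ with $\|Q_j-Q\|\le2^{-j}t_0$ and $Q_j^*b_j=0$ for a unit vector $b_j$ (Lemma \ref{cut}). Since $Q_j\to Q$, the spectrum remains $\sigma$. Then add the compact operator $\sum_j(\beta_{j+1}/\beta_j)\,b_{j+1}\otimes b_j$, whose norm is at most $2t_0$, and put $\Pi_0x=\sum_j\ip x{b_j}z^j/\beta_j\in\LL_0$. We have $\Pi_0S_0=z\Pi_0$. The last perturbation vanishes on the invariant subspace $\ker\Pi_0$, so $\sigma(S_0)=\sigma$ by Fact \ref{three}.
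\end{proof}

\section{Amplifiers}\label{sec3}

The next proposition is the only place where we use that $0\in\partial\Omega$.

\begin{proposition}\label{amp}
Let $S=S'\oplus Q\oplus Q\oplus\cdots$, where $S'$ acts on $\HH_m$ and $\sigma(S)=\sigma$. Let $f,g\in\HH_m$ satisfy $S^{*n}f=0$ and $S^ng=0$ for large $n$, and $\ip{S^ng}{f}=0$ for all $n\ge0$. Let $\tau>0$. There are $Q',a,b$ as in Lemma \ref{cut}(c) applied to $Q$, a number $\delta>0$ and an integer $\ell\ge1$ with the following properties.

Let $S^\circ_\ell$ be obtained from $S$ by replacing $Q$ by $Q'$ on the first $\ell$ copies of $Z$ orthogonal to $\HH_m$. Let $a_j,b_j$ be the vectors $a,b$ in the $j$-th of these copies, put $b_0=f$ and $a_{\ell+1}=g$, and define
\[A_\ell=S_\ell^\circ+\delta\sum_{j=0}^{\ell}a_{j+1}\otimes b_j .\]
Then:
\begin{enumerate}
\item $A_\ell-S$ is compact, $\|A_\ell-S\|<\tau$ and $\sigma(A_\ell)=\sigma$;
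\item $\|A_\ell^*h\|\le\tau\|h\|$ for $h\in\spn(b_1,\dots,b_\ell)$;
\item $|\ip xf|\,|\ip gy|<\tau$ for every annihilating pair $(x,y)$ of every operator in some norm neighbourhood of $A_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $Q'$ with $\|Q'-Q\|<\tau/2$. The norm of $\Delta=\sum_ja_{j+1}\otimes b_j$ is bounded independently of $\ell$, and $A_\ell^*b_j=\delta b_{j-1}$ for $1\le j\le\ell$. We can therefore fix $\delta$ so that the norm estimates in (1) and (2) hold for all $\ell$.

Let $\mu\notin\sigma$ and $R=(\mu-S^\circ_\ell)^{-1}$. The norm of $R$ is bounded independently of $\ell$. The vector $Rg$ is a finite combination of the vectors $S^ng$. Hence, for $1\le i\le\ell+1$ and $0\le j\le\ell$, the number $\ip{Ra_i}{b_j}$ equals $1/\mu$ if $i=j$, and $0$ otherwise. It follows that $R\Delta$ is nilpotent, that $\mu-A_\ell$ is invertible, and that
\begin{equation}\label{res}
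\ip{(\mu-A_\ell)^{-1}x}{y}=\ip{Rx}{y}+\delta\sum_{0\le i\le j\le\ell}\Big(\frac\delta\mu\Big)^{j-i}\ip{Rx}{b_i}\ip{Ra_{j+1}}{y}.
\end{equation}
Since $Q$ is a direct summand of $A_\ell$, this proves (1).

Choose a disc $U\subseteq\Omega\cap\{|\mu|<\delta\}$ contained in a closed connected unbounded set $\Lambda\subseteq\Omega$. Suppose that (3) fails for every $\ell$. Then there are operators $\widetilde A_\ell$, whose resolvents exist on $\Lambda$ and differ there from those of $A_\ell$ by at most $1$, and annihilating pairs $(x_\ell,y_\ell)$ for $\widetilde A_\ell$ with $|\ip{x_\ell}{f}|\,|\ip g{y_\ell}|\ge\tau$. By analytic continuation from infinity, $\ip{(\mu-\widetilde A_\ell)^{-1}x_\ell}{y_\ell}=0$ on $\Lambda$. So for $\mu\in U$ and $(x,y)=(x_\ell,y_\ell)$, the double sum in (\ref{res}) is bounded in $\ell$. Multiplying it by $\mu^2(\mu/\delta)^\ell$ and setting $k=\ell-j$, we get
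\begin{equation}\label{prod}
\lim_{\ell\to\infty}\ \sum_{i+k\le\ell}(\mu/\delta)^{i+k}X_{i,\ell}Y_{k,\ell}=0\qquad(\mu\in U).
\end{equation}
Here $X_{i,\ell}=\ip{x_\ell}{b_i}$ and $Y_{k,\ell}=\ip{a_{\ell+1-k}}{y_\ell}$ for $1\le i,k\le\ell$, and these numbers are uniformly bounded. The terms of index $0$ are the finite sums
\[X_{0,\ell}=\sum_{n\ge0}\ip{x_\ell}{S^{*n}f}\mu^{-n},\qquad Y_{0,\ell}=\sum_{n\ge0}\ip{S^ng}{y_\ell}\mu^{-n}.\]
Pass to a subsequence along which all these coefficients converge. Then the sums $\sum_i(\mu/\delta)^iX_{i,\ell}$ and $\sum_k(\mu/\delta)^kY_{k,\ell}$ converge to two functions holomorphic on $\{0<|\mu|<\delta\}$. The constant terms of their Laurent expansions are $\lim\ip{x_\ell}{f}$ and $\lim\ip g{y_\ell}$, so neither function is identically zero. But their product vanishes on $U$, by (\ref{prod}) and dominated convergence. This contradiction proves (3) for some $\ell$.
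\end{proof}

\section{One step of the construction}\label{sec4}

\begin{proposition}\label{step}
Let $(S,\Pi)$ be admissible, let $\xi\in\bigcup_m\HH_m$ be a unit vector, and let $0<\varepsilon<1$. There are an admissible pair $(S^+,\Pi^+)$, a finite set $\PP$ of polynomials vanishing at $0$, and a number $\varrho>0$ such that
\begin{itemize}
\item[(P1)] $S^+-S$ is compact, $\|S^+-S\|<\varepsilon$, $\|G^+-G\|<\varepsilon$, and $Y+\C\xi\subseteq Y^+$.
\end{itemize}
Moreover, if $\|\tS-S^+\|\le\varrho$ and $(x,y)$ is an annihilating pair for $\tS$ with $\|Gx\|\ge\varepsilon$, there are $w\in W$ and $p\in\PP$ such that, with $D=P^+-P$,
\begin{itemize}
\item[(P2)] $\|w\|\le\varepsilon+2\|Dx\|\,\|Dy\|/\|Gx\|$;
\item[(P3)] $|\ip{\tS^nx}{Dy-G^*w}|\le\varepsilon$ for $1\le n\le1/\varepsilon$;
\item[(P4)] for every $s\in W$ with $\|s\|\le1$,
\[\big|\ip{p(\tS)x}{P^+y+(G^+)^*s}-\ip{\xi}{Py+G^*(w+s)}\big|\le\varepsilon .\]
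\end{itemize}
\end{proposition}

\subsection{Definition of the operator $S^+$}
We modify $S$ in six stages, by compact perturbations, and keep the name $S$ for the current operator. A copy of $Z$ ceases to be fresh once it has been used. In Stages 1--5 every perturbation has its range in $\ker\Pi$. Hence the relations $\Pi S=z\Pi$ and $S^*G^*=G^*Q_W^*$ persist, and $S^*|_Y$ does not change. The perturbations of Stages 1--3 are chosen with total norm less than $\varepsilon/2$.

\smallskip
$\bullet$ \textbf{Stage 1: incorporating $\xi$.}
Increase $m$ so that $\xi\in\HH_m$ and the invariant subspace $X=\HH_m\ominus Y$ contains a previously fresh copy of $Z$. Then $S|_X\in\CC$, by Fact \ref{three} and because $Q$ is a direct summand of it. By Lemma \ref{cut}(b), after a perturbation acting within $X$, the vector $\xi-P\xi$ lies in a finite-dimensional subspace $L_0\subseteq X$ which is invariant under $(S|_X)^*$ and on which this operator is nilpotent.

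Let $Y^0$ be the image under $\Pi^*$ of the Laurent polynomials in $\LL_d$. It is dense in $Y$. By a further small perturbation, which vanishes on $\ker\Pi$ and has its range in $L_0$, we arrange that $PS^*L_0\subseteq Y^0$. The spectrum is still $\sigma$, by Fact \ref{three} applied to $\ker\Pi$.

Now $S^*$ makes $Y^0\oplus L_0$ a module over the ring of polynomials in one variable. On $Y^0$ it acts as a backward shift, which is surjective and locally nilpotent. So $Y^0$ is a divisible submodule, and therefore a direct summand. In other words, there is a linear map $J:L_0\to Y$ such that $(I-J)L_0$ is invariant under $S^*$. On this subspace $S^*$ is similar to $(S|_X)^*|_{L_0}$, hence nilpotent.

\smallskip
$\bullet$ \textbf{Stage 2: the slots.}
Fix an integer $\nu>4/\varepsilon^4$, and let $\iota_1,\dots,\iota_\nu:Z\to\HH$ be the embeddings of $\nu$ fresh copies. Since $G$ is compact, Lemma \ref{cut}(b) gives an arbitrarily small compact perturbation $R\in\CC$ of $Q_W$, and a finite-dimensional $R^*$-invariant subspace $L\subseteq W$ on which $R^*$ is nilpotent, such that
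\begin{equation}\label{PL}
\|G-P_LG\|\le\varepsilon/4 .
\end{equation}
On each of the $\nu$ copies replace $Q$ by $Q+(R-Q_W)P_W$, whose spectrum lies in $\sigma$ by Fact \ref{three} applied to $W^\perp$. Then add to $S$ the operator
\[\varepsilon\sum_{i=1}^\nu\iota_iP_L(Q_W-R)G .\]
It vanishes on $\ker\Pi$, so the spectrum remains $\sigma$. For $v\in L$ we now have $S^*\iota_iv=\iota_iR^*v+\varepsilon G^*(Q_W^*-R^*)v$, that is
\[S^*(\iota_iv-\varepsilon G^*v)=\iota_iR^*v-\varepsilon G^*R^*v .\]

Let $E=\iota_1L\oplus\dots\oplus\iota_\nu L\oplus L_0$, and extend $J$ to a map from $E$ to $Y$ by $J\iota_iv=\varepsilon G^*v$. The image under $I-J$ of each summand of $E$ is invariant under $S^*$, which is nilpotent on it. We can therefore choose an orthonormal basis $g_1,\dots,g_N$ of $E$, running through the summands in the order displayed, such that the vectors $f_k=g_k-Jg_k$ satisfy
\begin{equation}\label{flag}
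S^*f_k\in\spn(f_l:\ l<k).
\end{equation}
Since $E\perp Y$, we have $\ip{g_k}{f_l}=\delta_{kl}$. We say that $k$ \emph{belongs to slot $i$} if $g_k\in\iota_iL$.

\smallskip
$\bullet$ \textbf{Stage 3: finite orbits.}
Increase $m$ again, so that $\HH_m$ contains all the copies used so far and one more. The operator $S^*$ is quasinilpotent on its invariant subspace $Y\oplus E$. As in Stage 1, the restriction of $S$ to $X'=\HH_m\ominus(Y\oplus E)$ belongs to $\CC$. By (\ref{flag}) and the invariance of $\ker\Pi$,
\[Sg_k\in\spn(g_l:\ l>k)+X' .\]
By Lemma \ref{cut}(a), after a perturbation acting within $X'$, all the vectors $P_{X'}Sg_k$ lie in a finite-dimensional invariant subspace $M_0\subseteq X'$ on which $S$ is nilpotent. Neither (\ref{flag}) nor the spectrum is affected. Thus the ordered family of pairs $(g_\alpha,f_\alpha)$ satisfies
\begin{equation}\label{tri}
\begin{gathered}
\ip{g_\alpha}{f_\beta}=\delta_{\alpha\beta},\qquad g_\alpha\in\ker\Pi,\qquad f_\alpha\perp M_0,\\
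S^*f_\alpha\in\spn(f_\beta:\beta<\alpha),\qquad Sg_\alpha\in\spn(g_\beta:\beta>\alpha)+M_0 .
\end{gathered}
\end{equation}

Denote by $S^\flat$ the operator obtained at this point, and put
\[\xi'=\xi-\sum_{k=1}^N\ip{\xi}{f_k}g_k .\]
Next we fix a small $\tau>0$, with $\tau\sqrt N\le\varepsilon^2/4$. The constants in the symbols $O(\tau)$ below depend only on objects defined up to now, and $\tau$ is chosen so small that all these terms are at most $\varepsilon$. The perturbations of Stages 4--6 will have total norm less than $\tau$.

\smallskip
$\bullet$ \textbf{Stage 4: the amplifiers.}
For each pair $1\le k<l\le N$ in turn, apply Proposition \ref{amp} with $f=f_k$, $g=g_l$ and a tolerance at most $\tau^2$. Insert the new pairs $(a_1,b_1),\dots,(a_\ell,b_\ell)$ into the ordered family, immediately after $(g_k,f_k)$. Latin indices continue to refer to the $N$ original pairs.

The hypotheses of Proposition \ref{amp} follow from (\ref{tri}). The formula for $A_\ell$ shows that (\ref{tri}) holds for the enlarged family and the new operator, which is unchanged on $M_0$. So the procedure can be repeated. We take each perturbation, here and in the next two stages, so small that the operator stays in all the open neighbourhoods already given by Proposition \ref{amp}(3).

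Let $B$ be the span of all the inserted vectors $b_j$, and let $F$ be the span of all the vectors $f_\alpha$. Then
\[Y+F=Y\oplus E\oplus B\qquad\text{and}\qquad \xi'\perp F .\]

\smallskip
$\bullet$ \textbf{Stage 5: a single chain.}
Add to $S$ the operator $\eta\sum_\alpha g_{\alpha+1}\otimes f_\alpha$, where $\alpha+1$ is the successor of $\alpha$. Choose the small number $\eta>0$ so that, for every $\alpha$ but the last, the coefficient of $f_\alpha$ in $S^*f_{\alpha+1}$ is non-zero. The last vector $f$ of the family is then cyclic for the nilpotent operator $S^*|_F$.

\smallskip
$\bullet$ \textbf{Stage 6: the new polar part.}
Let $d'=\dim F$ and
\[\Phi x=\sum_{j=0}^{d'-1}\ip{S^jx}{f}\,z^{-d-1-j}.\]
Then $\ker\Phi=F^\perp$ and $z\Phi x=\Phi Sx+\ip xf z^{-d}$. By the first line of (\ref{tri}), $\Pi$ maps $F^\perp$ onto $\LL_d$. Choose $\zeta\in(Y+F)\cap F^\perp$ with $\Pi\zeta=z^{-d}$. For a small $\theta>0$, define
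\[S^+=S+\theta\,\zeta\otimes f,\qquad \Pi^+=\Pi+\theta\Phi .\]
Since $\Phi\zeta=0$,
\[\Pi^+S^+x=z\Pi x+\theta\ip xf z^{-d}+\theta\Phi Sx=z\Pi^+x .\]
The maps $\Pi$ and $\Phi$ involve different powers of $z$. So $\Pi^+$ maps $\HH$ onto $\LL_{d+d'}$, and $Y^+=Y+F$. The perturbations of Stages 5 and 6 vanish on the invariant subspace $(Y^+)^\perp$, and the compression to $Y^+$ is quasinilpotent before and after them. Hence $\sigma(S^+)=\sigma$ by Fact \ref{three}, and $(S^+,\Pi^+)$ is admissible. We take $\theta$ so small that $\|G^+-G\|<\tau$. Property (P1) follows.

\subsection{Definition of the set $\PP$}
The set
\[\mathcal K=\{x\in\HH:\ \|x\|\le1,\ \max_{k\le N}|\ip x{f_k}|\ge\tau\}\]
is weakly compact. If $x\in\mathcal K$ then $\Phi x\ne0$, so $z\Pi^+x$ has order at most $-d$. On the other hand $\Pi^+\xi'=\Pi\xi$ belongs to $\LL_d$. Since $\Pi^+$ is an isomorphism on $Y^+$, Lemma \ref{series}(a) gives a polynomial $p$ with $p(0)=0$ and
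\[\|P^+(p(S^+)x-\xi')\|<\tau .\]
The operator $P^+p(S^+)$ is compact, because $\Pi^+p(S^+)=p(z)\Pi^+$. So the inequality holds on a weak neighbourhood of $x$ in $\mathcal K$, and a finite set $\PP$ of such polynomials suffices for all $x\in\mathcal K$.

Choose $0<\varrho<\tau$ so small that every $\tS$ with $\|\tS-S^+\|\le\varrho$ lies in all the neighbourhoods of Stage 4, and satisfies
\begin{equation}\label{reach}
\min_{p\in\PP}\|P^+(p(\tS)x-\xi')\|<2\tau\qquad(x\in\mathcal K).
\end{equation}

\subsection{Proof of Property (P2)}
Let $\tS$ and $(x,y)$ be as in the statement. By Stage 4,
\begin{equation}\label{constraint}
|\ip x{f_k}|\,|\ip{g_l}{y}|<\tau^2\qquad(1\le k<l\le N).
\end{equation}
Put $u_i=P_L\iota_i^*x$. The numbers $\ip x{f_k}$, for $k$ in slot $i$, are the coordinates of $u_i-\varepsilon P_LGx$ in an orthonormal basis of $L$. If they all have modulus less than $\tau$, then (\ref{PL}) and $\|Gx\|\ge\varepsilon$ give
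\begin{equation}\label{slot}
\|u_i\|\ge\varepsilon\big(\|Gx\|-\varepsilon/4\big)-\tau\sqrt N\ge\varepsilon\|Gx\|/2\ge\varepsilon^2/2 .
\end{equation}
As $\sum_i\|u_i\|^2\le1$ and $\nu>4/\varepsilon^4$, this cannot happen in every slot. Hence $x\in\mathcal K$, and the least $k_0$ with $|\ip x{f_{k_0}}|\ge\tau$ belongs to some slot $i_0$. This index is the cut: by (\ref{constraint}), $|\ip{g_l}{y}|<\tau$ for all $l>k_0$.

Define $v_1,\dots,v_{i_0}\in L$ and $w\in W$ by
\[\sum_{k\le k_0}\ip y{g_k}g_k=\sum_{i\le i_0}\iota_iv_i,\qquad w=\varepsilon\sum_{i\le i_0}v_i .\]
Inequality (\ref{slot}) holds for $i<i_0$. Since the spaces $\iota_iL$ are orthogonal subspaces of the range of $D$,
\[\|w\|\le\varepsilon\|v_{i_0}\|+\frac{2}{\|Gx\|}\sum_{i<i_0}\|u_i\|\,\|v_i\|\le\varepsilon+\frac{2\|Dx\|\,\|Dy\|}{\|Gx\|}.\]

\subsection{Proof of Property (P3)}
We have $Dy=P_Ey+P_By$, $g_k=f_k+Jg_k$ and $J\sum_i\iota_iv_i=G^*w$. Therefore
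\begin{equation}\label{decomp}
Dy=G^*w+h+r,\qquad h=\sum_{k\le k_0}\ip y{g_k}f_k+P_By\in F,\qquad\|r\|\le\tau\sqrt N,
\end{equation}
where $r=\sum_{l>k_0}\ip y{g_l}g_l$.

Let $1\le n\le1/\varepsilon$ and $k\le k_0$. By (\ref{flag}), $(S^\flat)^{*n}f_k$ is a combination of the vectors $f_l$, $l<k_0$, and $|\ip x{f_l}|<\tau$ for these $l$. As $\|\tS-S^\flat\|<2\tau$, we get $\ip{\tS^nx}{f_k}=O(\tau)$.

The space $B$ is the orthogonal sum of at most $N^2$ subspaces, one for each amplifier. On each of them $\tS^*$ has norm at most $3\tau$, by Proposition \ref{amp}(2). Thus $\|\tS^*P_By\|\le3N\tau$, and $\ip{\tS^nx}{P_By}=O(\tau)$ because $n\ge1$. Altogether $\ip{\tS^nx}{h+r}=O(\tau)$, which is (P3).

\subsection{Proof of Property (P4)}
Let $p\in\PP$ be given by (\ref{reach}). The vector $y'=P^+y+(G^+)^*s$ lies in $Y^+$ and has norm at most $2+\|G\|$. Hence
\[\ip{p(\tS)x}{y'}=\ip{\xi'}{y'}+O(\tau).\]
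By (\ref{decomp}) and $\|G^+-G\|<\tau$, the vector $y'$ is within $O(\tau)$ of $Py+G^*(w+s)+h$. Now $\xi'$ is orthogonal to $h\in F$, and $\xi-\xi'\in E$ is orthogonal to $Py+G^*(w+s)\in Y$. So
\[\ip{\xi'}{y'}=\ip{\xi}{Py+G^*(w+s)}+O(\tau).\]
This completes the proof of Proposition \ref{step}.\qed

\section{Transitive compact perturbations: proof of Theorem \ref{th3}}\label{sec5}

\subsection{Definition of the limit operator}
Let $(\xi_n)_{n\ge0}$ be a sequence of unit vectors of $\bigcup_m\HH_m$ which is dense in the unit sphere of $\HH$, and in which every term is repeated infinitely often. Start from the pair $(S_0,\Pi_0)$ of Fact \ref{start}, and put $\varepsilon_0=t_0$. Applying Proposition \ref{step} to $(S_n,\Pi_n)$, $\xi_n$ and $\varepsilon_n$ gives $(S_{n+1},\Pi_{n+1})$, $\PP_n$ and $\varrho_n$. It remains to say how $\varepsilon_n$ is chosen for $n\ge1$.

The number
\[\kappa_n=\min\big\{\|G_nx\|:\ \|x\|\le1,\ \max_{j<n}|\ip x{\xi_j}|\ge1/2\big\}\]
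exists because $G_n$ is compact. It is positive because $\ker G_n=Y_n^\perp$ and $\xi_j\in Y_n$ for $j<n$. For a polynomial $p=\sum c_kz^k$, put $|p|=\sum|c_k|(\|S_0\|+2)^k$. We require
\begin{equation}\label{choice}
\varepsilon_n\le\min\Big(\frac{\varepsilon_{n-1}}2,\frac{\varrho_{n-1}}2,\frac{\kappa_n}4\Big),\qquad \varepsilon_n\max(\deg p,|p|)\le\frac1n\quad(p\in\PP_{n-1}).
\end{equation}
Then $\sum_{k\ge n}\varepsilon_k\le2\varepsilon_n$. So $S_n$ and $G_n$ converge in norm to operators $S_\infty$ and $G_\infty$. The operator $S_\infty-\widehat T$ is compact and has norm at most $5t_0$. For all $n$ we have $\|S_\infty-S_{n+1}\|\le\varrho_n$, and $\|p(S_\infty)\|\le|p|$ for every polynomial $p$. The projections $P_n$ increase strongly to the identity.

Moreover \emph{$G_\infty$ is injective}. Indeed, a unit vector $x$ satisfies $|\ip x{\xi_j}|\ge1/2$ for some $j$, and then $\|G_\infty x\|\ge\kappa_n-2\varepsilon_n>0$ for $n>j$.

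\subsection{The limit operator is transitive}
Suppose that $(x,y)$ is an annihilating pair for $S_\infty$, and let $\kappa=\|G_\infty x\|/2>0$. For all large $n$ we have $\|G_nx\|\ge\kappa\ge\varepsilon_n$. Proposition \ref{step}, with $\tS=S_\infty$, then provides $w_n\in W$ and $p_n\in\PP_n$. The projections $D_n=P_{n+1}-P_n$ are mutually orthogonal, so $\sum\|D_nx\|\,\|D_ny\|\le1$. By (P2), the series $\sum\|w_n\|$ converges. Put $s_n=\sum_{k\ge n}w_k$, so that $s_n\to0$.

Let $n$ be so large that $\sum_{k\ge n}\|w_k\|\le1$. From $y=P_{n+1}y+\sum_{k>n}D_ky$ we obtain
\begin{equation}\label{tail}
y-\big(P_{n+1}y+G_{n+1}^*s_{n+1}\big)=\sum_{k>n}(D_ky-G_k^*w_k)+\sum_{k>n}(G_k-G_{n+1})^*w_k .
\end{equation}
Take the inner product of $p_n(S_\infty)x$ with both sides. The polynomial $p_n$ vanishes at $0$, and $\deg p_n\le1/\varepsilon_k$ for $k>n$. So by (P3), the first sum contributes at most $|p_n|\sum_{k>n}\varepsilon_k\le2\varepsilon_{n+1}|p_n|$. The second sum has norm at most $2\varepsilon_{n+1}$. Since $\ip{p_n(S_\infty)x}{y}=0$, (\ref{choice}) gives
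\[\big|\ip{p_n(S_\infty)x}{P_{n+1}y+G_{n+1}^*s_{n+1}}\big|\le4\varepsilon_{n+1}|p_n|\le\frac4{n+1}.\]
Property (P4), with $s=s_{n+1}$, now yields
\[\big|\ip{\xi_n}{P_ny+G_n^*s_n}\big|\le\varepsilon_n+\frac4{n+1}.\]
But $P_ny+G_n^*s_n$ tends to $y$ in norm. Hence $\ip{\xi_n}{y}\to0$. As every term of the dense sequence $(\xi_n)$ occurs infinitely often, $y=0$, which is absurd.

So $S_\infty$ is transitive. Since $t_0$ is arbitrarily small, Theorem \ref{th3} is proved.\qed

\section{Existence of Laurent points: proofs of Theorems \ref{th1} and \ref{th2}}\label{sec6}

In both theorems, the necessity of the conditions was explained in the introduction. For sufficiency we only have to exhibit a Laurent point.

\subsection{Proof of Theorem \ref{th1}}
Let $q=\pi(T)$ be quasinilpotent but not nilpotent. Then (O1) and (O2) fail, and $\RR=\RR(T)$ is the closure of the polynomials in $q$. We show that $0$ is a Laurent point. Let $I_k$ be the closure of $q^k\RR$.

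\smallskip
\textbf{Case 1: $q^k\in I_{k+1}$ for some $k\ge0$.}
Then multiplication by $q$ has dense range in the non-zero Banach space $I_k$. Consider the Fr\'echet space of sequences $(r_n)_{n\in\Z}$ in $I_k$ such that $r_{n+1}=qr_n$ for all $n$. The abstract Mittag-Leffler theorem (see \cite{Es}) states that the limit of a projective sequence of complete metric spaces, with continuous maps of dense range, projects densely into each of them. So each coordinate map $(r_n)\mapsto r_j$ has dense range in $I_k$, and in particular is non-zero. By Baire's theorem there is such a sequence with $r_n\ne0$ for all $n$. By Baire's theorem again, there is $\psi\in\RR^*$ with $\psi(r_n)\ne0$ for all $n$.

The functionals $\varphi_n(r)=\psi(r_nr)$ are non-zero, and $\|\varphi_n\|\le\|\psi\|\,\|r_0\|\,\|q^n\|$ for $n\ge0$. They satisfy (\ref{laurent}).

\smallskip
\textbf{Case 2: $q^k\notin I_{k+1}$ for all $k\ge0$.}
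Then the classes of $1,q,\dots,q^k$ form a basis of $\RR/I_{k+1}$. So there are $\psi_k\in\RR^*$ with $\psi_k(q^j)=\delta_{jk}$ for all $j\ge0$. Put $\psi_k=0$ for $k<0$, so that $\psi_k(qr)=\psi_{k-1}(r)$ for all $k\in\Z$. Define
\[c_j=\Big(j!\max_{k\le2j}\|\psi_k\|\Big)^{-1},\qquad \varphi_n=\sum_{j\ge0}c_j\psi_{j-n}\quad(n\in\Z).\]
These series converge in norm, and $\|\varphi_n\|\le\sum_{j\ge n}1/j!$ for $n\ge0$. Also $\varphi_n(q^k)=c_{n+k}\ne0$ for large $k$. So (\ref{laurent}) holds again.\qed

\subsection{Proof of Theorem \ref{th2}}
A point of the disc which lies on the outer boundary of $\sigma_e(T)$ is on the boundary circle of the disc. Replacing $T$ by $\alpha T+\beta$, we may assume that this point is $0$, and that the open disc is $U=\{z:\operatorname{Re}(1/z)>1\}$. For a rational function $r$ with poles off $\sigma_e(T)$, the spectral mapping theorem gives $\sup_U|r|\le\|r(\pi(T))\|$.

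Let $\chi\ge0$ be a non-zero smooth function with compact support in $(0,1)$, and let $\Psi(\zeta)=\int_0^1\chi(t)e^{t\zeta}\,dt$. Integrating by parts, we get $|\Psi(\zeta)|\le C_k|\zeta|^{-k}e^{\max(\operatorname{Re}\zeta,0)}$ for every $k\ge0$. For $n\in\Z$ put
\[\varphi_n\big(r(\pi(T))\big)=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=s}r(1/\zeta)\,\zeta^{-n}\,\Psi(\zeta)\,d\zeta .\]
The integral does not depend on $s\ge1$, and is bounded by a constant multiple of $\sup_U|r|$. So it defines a continuous functional on $\RR(T)$, and the first relation in (\ref{laurent}) holds with $\lambda=0$. Taking $s=n\ge1$ gives $\|\varphi_n\|\le C(e/n)^n$. Finally, if $k\ge0$ and $n+k\ge1$, moving the line of integration to the left gives
\[\varphi_n(\pi(T)^k)=\int_0^1\frac{t^{n+k-1}}{(n+k-1)!}\,\chi(t)\,dt>0 .\]
Hence $0$ is a Laurent point.\qed

\subsection{Proofs of the corollaries}
For Corollary \ref{cor1}, let $V$ be a weighted shift with positive weights, decreasing to $0$ so fast that $\|V^n\|\le2^{-n}\omega_n$ for all $n\ge1$. Let $T_0$ be the direct sum of infinitely many copies of $V$ and of one nilpotent Jordan cell of size $2$. By Theorem \ref{th1}, $T_0+K$ is transitive for some compact $K$ with $\|K\|\le1/2$. This operator has norm at least $1/2$, and its spectrum equals its essential spectrum $\{0\}$. Take $T=(T_0+K)/\|T_0+K\|$.

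Corollary \ref{cor2} follows from Theorem \ref{th2}: the operator $A\oplus N-\lambda$ is invertible for $\lambda$ outside the disc, and is not semi-Fredholm for $\lambda$ in the disc.

We turn to Corollary \ref{cor3}. By (B), the operators described there are the operators $\lambda+V$, where $V$ is a limit of nilpotent operators. They form a closed set, because $|\lambda|\le\|\lambda+V\|$, and this set contains all transitive operators. Conversely, let $V$ be nilpotent. Its kernel $X$ has infinite dimension, so it carries a quasinilpotent operator $V_0$ with no compact power. For $\eta>0$, the triangular operator $V+\eta V_0P_X$ is quasinilpotent and has no compact power. By Theorem \ref{th1}, $V$ is a limit of transitive operators, and so is $\lambda+V$.\qed

\section{Final remarks and comments}\label{sec7}

\subsection{Lomonosov's inequality}
The operators constructed here satisfy $G_\infty S_\infty=Q_WG_\infty$, with $G_\infty$ compact and injective. Consequently
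\[|\ip{p(S_\infty)x}{G_\infty^*w}|\le\|p(S_\infty)\|_e\,\|G_\infty x\|\,\|w\|\]
for all $x$, $w$ and $p$. So (\ref{lom}) holds, up to a constant, for every $x$ and a dense set of vectors $y$. The inequality which produces invariant subspaces in \cite[Section 7]{GR} is thus built into the construction. By (\ref{tail}), all that the later steps can do to an annihilating pair is, up to negligible errors, to add a small vector of the form $G_\infty^*w$ to $y$.

\subsection{What the method does not cover}
Theorems \ref{th1} and \ref{th2} decide the existence of a transitive compact perturbation for every operator whose essential spectrum has connected complement, unless this set is a continuum with empty interior and more than one point. Theorem \ref{th3} does not apply to a self-adjoint or unitary operator with infinite essential spectrum. In that case $\RR(T)$ is the algebra of all continuous functions on $\sigma_e(T)$, so (\ref{laurent}) forces the measure $\varphi_0$ to be carried by $\{\lambda\}$, and then $\varphi_1=0$. Any treatment of the self-adjoint case must use the complex scalars in an essential way: by a theorem of Simoni\v c \cite{Si}, every compact perturbation of a self-adjoint operator on an infinite-dimensional real Hilbert space has a non-trivial invariant closed subspace.

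\end{document}
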